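# Polarized abelian varieties over finite fields: existence of principal polarizations and a description by lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine from the Weil polynomial whether an isogeny class of abelian varieties over a finite field contains a principally polarized variety. There is no restriction on the field, the dimension or the Newton polygon. This computes the obstruction introduced by Howe. We also describe all polarized abelian varieties over all finite fields by Hermitian forms and lattices. Over $\mathbf F_p$, away from the real Weil numbers, the description is the Deligne–Howe description without the ordinarity hypothesis, with an explicit rule for the CM type. The main tool is a reciprocity law for a quadratic form on the Tate and Dieudonné modules.

## 1. Introduction

Let $k=\mathbf F_q$ with $q=p^a$. For a Weil $q$-number $\pi$, put $\bar\pi=q/\pi$. Honda–Tate theory classifies abelian varieties over $k$ up to isogeny, but it leaves two questions about polarizations open. Which isogeny classes contain a principally polarized variety? And how can the polarized varieties be described by linear algebra?

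### 1.1. Known results

Howe [H1] answered both questions for ordinary varieties, using Deligne's equivalence [De].

For a general isogeny class, Howe [H2] defined an obstruction to principal polarizability in a finite $2$-torsion group. He computed the group and gave sufficient conditions for the obstruction to vanish, but the obstruction itself was not determined. Surfaces were settled in [HMNR], where the last case required constructing a polarization by hand. The tables of [DKRV] left 3037 isogeny classes undecided.

The unpolarized category was described over $\mathbf F_p$ by Centeleghe and Stix [CS1], and over larger fields in [CS2, BKM2, Ry]. Polarizations were described for almost ordinary varieties [OS] and for varieties isogenous to powers of elliptic curves [KNRR, IKY]. Bergström, Karemaker and Marseglia [BKM1] treated squarefree isogeny classes over $\mathbf F_p$ in which some variety has a canonical lifting. Their answer involves an undetermined unit, and they show by example that the unit matters.

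There is also a group-theoretic theory. Kottwitz [K2] classified polarized isogeny classes by triples with vanishing cohomological invariant. The Langlands–Rapoport conjecture [LR] refines this using Galois gerbs. See [Mi] for the PEL case, and [Ki] for a general theorem that holds up to an undetermined adelic twist. The Hodge conjecture for CM abelian varieties, which underlies the motivic approach to [LR], was recently announced in [OA]. We do not use [LR, Mi, OA].

### 1.2. New results

Let $f$ be a Weil polynomial of degree $2g$ without real roots. Write $f(x)=x^gf^+(x+q/x)$ and put
$$\Delta(f)=f^+(2\sqrt q)\,f^+(-2\sqrt q)=\prod(\alpha-\bar\alpha)^2 ,$$
where the product runs over the $g$ conjugate pairs of roots. This integer has sign $(-1)^g$. If it is a square, then $g$ is even and
$$\Theta(f)=f^+(2\sqrt q)+f^+(-2\sqrt q)+2\sqrt{\Delta(f)}$$
is a positive integer. Throughout, $\sqrt\Delta$ denotes the positive root.

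**Principal polarizations.** Let $f=\prod f_i$ be the Weil polynomial of any abelian variety over $k$, where the $f_i$ are powers of distinct irreducible polynomials. Let $\pi_i$ be a root of $f_i$, and put $K_i=\mathbf Q(\pi_i)$ and $\eta_i=\pi_i-\bar\pi_i$. Call a prime $\mathfrak p$ of $K_i$ *symmetric* if $\bar{\mathfrak p}=\mathfrak p$. We form a graph on the indices $i$.

* The vertex $i$ is *rigid* if no symmetric prime of $K_i$ contains $\eta_i$.
* Vertices $i\neq j$ are *joined* if there are symmetric primes $\mathfrak p_i\not\ni\eta_i$ and $\mathfrak p_j\not\ni\eta_j$ above the same prime $\ell$ such that $\pi_i\bmod\mathfrak p_i$ and $\pi_j\bmod\mathfrak p_j$ have the same minimal polynomial over $\mathbf F_\ell$.

Such an $\ell$ divides the resultant of $f_i$ and $f_j$, so the graph is found by a finite computation.

If $i$ is rigid, then $\Delta(f_i)$ is a square and no prime above $p$ is symmetric (§4). Thus $\alpha\mapsto q/\alpha$ interchanges the $\mathbf Q_p$-irreducible factors of $f_i$ in pairs. Choose one factor from each pair, and let $f_i^\circ\in\mathbf Z_p[x]$ be their product, with multiplicities. Define
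$$\varepsilon_i=\frac{(-1)^{\operatorname{ord}_p(f_i^\circ(0))/a}}{\sqrt{\Delta(f_i)}}\prod_{f_i^\circ(\alpha)=0}\Big(\alpha-\frac q\alpha\Big)\in\{\pm1\},$$
where roots are counted with multiplicity. The proof shows that $\varepsilon_i$ does not depend on the choices.

**Theorem 1.** *The isogeny class of $f$ contains a principally polarized variety if and only if $\prod_{i\in S}\varepsilon_i=1$ for every connected component $S$ of the graph all of whose vertices are rigid. If $q$ is not a square, then $\varepsilon_i=(-1)^{\operatorname{ord}_p\Theta(f_i)}$.*

The graph is a repackaging of Howe's obstruction group. The new content is the value of the obstruction.

**Prime fields.** Let $\Pi\subset\mathbf C$ be a Galois-stable set of non-real Weil $p$-numbers, for instance all of them. A *Deligne module* is a free $\mathbf Z$-module of finite rank with a semisimple endomorphism $\pi$ whose eigenvalues lie in $\Pi$, such that $\bar\pi=p/\pi$ is also an endomorphism. On the dual lattice, $\pi$ acts as the transpose of $\bar\pi$.

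Call a decomposition $\Pi=\Phi\sqcup\bar\Phi$ *admissible* if
$$\prod_{\alpha\in\Phi,\ f(\alpha)=0}(\alpha-\bar\alpha)=(-1)^{\operatorname{ord}_p\Theta(f)}\sqrt{\Delta(f)}\tag{1}$$
for every squarefree monic $f\in\mathbf Z[x]$ with roots in $\Pi$ such that $\Delta(f)$ is a square. For finite $\Pi$ this is a finite linear system over $\mathbf F_2$. For a Deligne module $\Lambda$, let $J_\Phi$ be the complex structure on $\Lambda\otimes\mathbf R$ that acts by $i$ on the $\pi$-eigenspaces with eigenvalues in $\Phi$.

**Theorem 2.** *Admissible $\Phi$ exist. For each of them there is an equivalence $A\mapsto\Lambda(A)$ from abelian varieties over $\mathbf F_p$ with Weil numbers in $\Pi$ to Deligne modules, with the following properties.*

1. *The completions of $\Lambda(A)$ are naturally the Tate modules and the Dieudonné module of $A$.*
2. *There is a natural isomorphism $\Lambda(A^\vee)\cong\Lambda(A)^\vee$.*
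3. *A homomorphism $A\to A^\vee$ is a polarization if and only if the corresponding bilinear form $\psi$ on $\Lambda(A)$ is alternating and $\psi(x,J_\Phi x)$ is positive definite.*

The existence of an unpolarized equivalence is due to [CS1]. Compared with [BKM1], Theorem 2 removes the lifting hypothesis, the squarefreeness hypothesis and the unknown unit.

**All finite fields.** Let $\Pi$ now be any finite set of pairwise non-conjugate Weil $q$-numbers. In §6.2 we attach to each $\pi\in\Pi$ the following data, by a recipe that does not mention abelian varieties:

* a central simple $\mathbf Q(\pi)$-algebra $D_\pi$ with a positive involution;
* a $D_\pi\otimes\mathbf A_f^p$-module $V_\pi$ and an isocrystal $(N_\pi,F)$ over $\bar k$ with an action of $D_\pi$;
* alternating forms $\psi$ on $V_\pi$ and $N_\pi$.

Let $D,V,N$ be their products over $\Pi$. Let $\mathcal C_\Pi$ be the category of triples $(X,T,M)$, where

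* $X$ is a finitely generated right $D$-module;
* $T\subset X\otimes_DV$ is a $\pi$-stable $\hat{\mathbf Z}^p$-lattice;
* $M\subset X\otimes_DN$ is a $W(\bar k)$-lattice with $pM\subset FM\subset M$ and $F^aM=\bar\pi M$.

Morphisms are $D$-linear maps that respect the lattices. A Hermitian form $h:X\times X\to D$ gives forms $\psi_h(x\otimes v,y\otimes v')=\psi(v,h(x,y)v')$ on $X\otimes_D V$ and $X\otimes_D N$.

**Theorem 3.** *The category of abelian varieties over $k$ whose Weil numbers are conjugates of elements of $\Pi$ is equivalent to $\mathcal C_\Pi$. Here $T$ is the Tate module and $M$ is the Dieudonné module over $\bar k$.*

*Polarizations correspond bijectively to positive definite Hermitian forms $h$ such that $\psi_h$ is integral on $T$ and $M$. The forms $\psi_h$ are the Weil pairings, up to one fixed unit in $\hat{\mathbf Z}^\times$. In particular, $h$ is principal exactly when $T$ and $M$ are self-dual.*

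Theorem 3 can be viewed as an explicit counterpart of the Langlands–Rapoport description, for polarizations of every degree.

## 2. Conventions and quoted results

Put $W=W(\bar k)$ and $P=W[1/p]$, with Frobenius $\sigma$. Fix embeddings $\mathbf C\supset\bar{\mathbf Q}\subset\bar P$, and an isomorphism $\hat{\mathbf Z}^p(1)\cong\hat{\mathbf Z}^p$ over $\bar k$.

For $A/k$ we write $T_\ell A$ and $V_\ell A$ for the Tate modules, and $V^pA$ for the prime-to-$p$ adelic Tate module. Let $M(A)$ be the covariant Dieudonné module over $W(k)$, and put $N(A)=M(A)\otimes P$. If $\pi$ is the Frobenius endomorphism, then $F^a=\bar\pi$ on $M(A)$.

A *quasi-polarization* is a positive rational multiple of a polarization. It gives alternating forms $\psi$ with $\psi(\pi x,y)=\psi(x,\bar\pi y)$. At $p$ we also have $\psi(Fx,Fy)=p\,\sigma\psi(x,y)$. If $\lambda$ is a quasi-polarization, the others are the $\lambda s$ with $s\in\operatorname{End}^0A$ symmetric and totally positive.

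**(T) Tate's theorems** [Ta, Wa]. The groups $\operatorname{Hom}(A,B)\otimes\mathbf Z_\ell$ are the groups of homomorphisms of Tate modules, or of Dieudonné modules when $\ell=p$. Varieties with a quasi-isogeny to $A$ correspond to pairs consisting of a $\pi$-stable lattice in $V^pA$ and a Dieudonné lattice in $M(A)[1/p]$. A quasi-polarization is a polarization, respectively a principal polarization, exactly when its forms are integral, respectively perfect, on the lattices.

**(C) Class field theory.** Let $K$ be a CM field with real subfield $K^+$. Let $\chi_v$ be the local quadratic characters of $K/K^+$, and let $\chi_K=\prod\chi_v$ on the *finite* ideles of $K^+$. The kernel of $\chi_K$ consists of the products $tz\bar z$, with $t\in K^+$ totally positive and $z$ a finite idele of $K$. For $t\in K^{+\times}$, the value $\chi_K(t)$ is the sign of the norm of $t$. If $\bar\eta=-\eta\ne0$, then $\chi_K$ restricts on the finite ideles of $\mathbf Q$ to the character of $\mathbf Q\big(\sqrt{N_{K^+/\mathbf Q}(\eta^2)}\big)$.

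**(K) The Kottwitz homomorphism** [K1]. For connected reductive $G/P$ there is a functorial homomorphism $\kappa:G(P)\to\pi_1(G)_{\operatorname{Gal}(\bar P/P)}$. For split $G$ it kills $G(W)$ and sends $\mu(p)$ to the class of the cocharacter $\mu$.

For a torus $\mathbf T/\mathbf Q_p$, it identifies the $\sigma$-conjugacy classes in $\mathbf T(P)$ with $X_*(\mathbf T)_{\operatorname{Gal}(\bar{\mathbf Q}_p/\mathbf Q_p)}$. If $P'/P$ is a finite extension splitting $\mathbf T$, with uniformizer $\varpi$, then $N_{P'/P}(\mu(\varpi))$ has class $\mu$.

**(CM) Reduction of CM varieties** ([K2, §§12–13]; see also [RZ, Wi]). Let $L$ be a CM algebra and $\Phi$ a CM type. Call $\xi\in L$ *$\Phi$-positive* if $\bar\xi=-\xi$ and $\operatorname{Im}\varphi(\xi)>0$ for all $\varphi\in\Phi$.

Let $B/\bar{\mathbf Q}$ have CM by $L$, with a quasi-polarization inducing conjugation on $L$. To match covariant Dieudonné theory, we say that $B$ has *type $\Phi$* if $L$ acts on $\operatorname{Lie}B$ through $\bar\Phi$. Then $H=H_1(B(\mathbf C),\mathbf Q)$ is isomorphic to $L$. Up to a universal sign, its Riemann form is $\operatorname{Tr}(\xi x\bar y)$ with $\xi$ a $\Phi$-positive element, and every such $\xi$ occurs.

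Let $\mathbf T_L$ be the torus of those $t\in L^\times$ with $t\bar t\in\mathbf Q^\times$. Let $\mu_\Phi$ be its cocharacter with weight $1$ on $\Phi$ and weight $0$ on $\bar\Phi$. For the reduction $\bar B$ there are $L$-linear similitudes
$$V^p\bar B\cong H\otimes\mathbf A_f^p,\qquad N(\bar B)\cong H\otimes P.$$
The second carries $F$ to $b\sigma$, where $b\in\mathbf T_L(P)$ has class $\mu_\Phi$. In particular, for a place $w\mid p$ of $L$, the slopes of $N(\bar B)_w$ have sum $|\Phi_w|$, where $\Phi_w$ is the set of $\varphi\in\Phi$ that induce $w$.

One further result, from [KMS], is stated in §6.3 and used only there.

## 3. A reciprocity law

In this section $f$ has degree $2g$ and no real roots, and $\Delta=\Delta(f)$ is a square. So $g$ is even.

An *$f$-space* over a field of characteristic zero is a symplectic space $(V,\psi)$ with a semisimple operator $\pi$ whose characteristic polynomial is $f$ and whose adjoint is $\bar\pi=q/\pi$. Put
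$$\eta=\pi-\bar\pi,\qquad Q(x,y)=\psi(x,\eta y).$$
The form $Q$ is symmetric, and $Q(x,x)=2\psi(x,\pi x)$. Its signed discriminant is $(-1)^g\det\eta=\Delta$ modulo squares, so it is trivial.

### 3.1. Clifford invariants

Over $\mathbf Q_\ell$ or $\mathbf R$, let $c(V)\in\{\pm1\}$ be the Clifford invariant of $Q$. Over $\mathbf Q_\ell$ it is $1$ if $Q$ is hyperbolic. Otherwise it is $-1$, and the anisotropic kernel of $Q$ has dimension $4$. Over $\mathbf R$ it is $(-1)^{\mathrm{signature}/4}$. Scaling $\psi$ does not change it.

**Lemma 4.** *In (a) and (b), let $V$ be an $f$-space over $\mathbf Q_\ell$, where $\ell=p$ is allowed. Put $K=\mathbf Q[\pi]$.*

(a) *Suppose $V=V_1\perp V_2$, where $Q$ is hyperbolic on $V_1$ and $V_2$ contains a $\psi$-self-dual lattice stable under $\pi,\bar\pi,\eta^{-1}$. Then $c(V)=1$.*

(b) *Let $s$ be a self-adjoint automorphism commuting with $\pi$. Replacing $\psi(x,y)$ by $\psi(x,sy)$ multiplies $c(V)$ by $\prod_{v\mid\ell}\chi_v(\det_Ks)$.*

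(c) *Suppose a CM algebra $L\ni\pi$ is an $f$-space over $\mathbf Q$ for the form $\operatorname{Tr}(\xi x\bar y)$, where $\xi$ is $\Phi$-positive. Then*
$$\prod_{\varphi\in\Phi}\varphi(\eta)=\sqrt\Delta\prod_\ell c(L\otimes\mathbf Q_\ell).$$

*Proof.* (a) The lattice is even and unimodular for $Q$. Hence the anisotropic kernel has dimension at most $2$.

(b) The form $Q$ is the trace of a Hermitian form over $K\otimes\mathbf Q_\ell$. Split places contribute hyperbolic spaces. At a non-split place $v$ there are two Hermitian forms of each positive rank, distinguished by $\chi_v(\det)$. As quadratic forms over $K_v^+$, they differ in the Witt group by the anisotropic quaternary form. The trace of that form again has non-trivial Clifford invariant [Mr, §2], since corestriction is an isomorphism on Brauer groups of $\ell$-adic fields.

(c) The left side has square $\Delta$. Let $r$ be the number of $\varphi\in\Phi$ with $\operatorname{Im}\varphi(\eta)<0$. The left side has sign $(-1)^{g/2+r}$. The signature of $Q$ is $2(g-2r)$, so this sign equals $c(L\otimes\mathbf R)$. Now apply Hilbert reciprocity. ∎

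### 3.2. The invariant at $p$

Suppose $Q$ is hyperbolic. Its maximal isotropic subspaces form two families, the *rulings*. For such a subspace $U$, choose a hyperbolic basis $e_1,e_1',\dots,e_g,e_g'$ with $U=\langle e_i\rangle$ and $Q(e_i,e_i')=1$. Let $\delta(U)$ be the inverse of the Pfaffian of $\psi$ in this basis.

Then $\delta(U)^2=\Delta$. An isometry of $Q$ multiplies the Pfaffian by its determinant. So $\delta$ is a bijection from the two rulings to $\{\pm\sqrt\Delta\}$. It is unchanged when $\psi$ is scaled. If $U$ is $\eta$-stable, then $U$ is also $\psi$-isotropic, and the Pfaffian is $\det(\psi(e_i,e_j'))=\det(-\eta^{-1}\mid U)$. Hence
$$\delta(U)=\det(\eta\mid U).\tag{2}$$

Now work over $P$. Every form in at least three variables over $P$ is isotropic, so $Q$ is hyperbolic. Let $G$ be the group of proper similitudes of $Q$.

In a hyperbolic basis, write $(a_1,\dots,a_g;m)$ for the cocharacter with weight $a_i$ on $e_i$ and weight $m-a_i$ on $e_i'$. The coroot lattice is given by $m=0$ and $\sum a_i$ even. So $\pi_1(G)$ has exactly two elements with $m=1$. We identify them with the rulings: $U$ corresponds to a cocharacter with weight $1$ on $U$ and weight $0$ on an isotropic complement. Since $g$ is even, $(a_i;1)$ corresponds to the ruling of $\langle e_i\rangle$ exactly when $\sum a_i$ is even.

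If $b\in G(P)$ has multiplier of valuation $1$, write $\delta[b]$ for the value of $\delta$ on the ruling $\kappa(b)$.

Let $(A,\lambda)$ be a quasi-polarized variety with Weil polynomial $f$. Choose a hyperbolic basis of $N(A)$, and let $\sigma_0$ be the $\sigma$-linear map that fixes it. Then $\sigma_0$ preserves each ruling. So does $F$, because $\delta(FU)=\sigma\delta(U)=\delta(U)$. Hence $F\sigma_0^{-1}$ lies in $G(P)$ and has multiplier $p$. Define
$$\delta_p(A,\lambda)=\delta[F\sigma_0^{-1}]\in\{\pm\sqrt\Delta\}.$$

This does not depend on the basis. Another basis replaces $\sigma_0$ by $\gamma\sigma_0\gamma^{-1}$ for an isometry $\gamma$. Interchanging the first two vectors of the new basis if necessary, we may take $\gamma$ proper. Then $F\sigma_0^{-1}$ is multiplied by $(\sigma_0\gamma\sigma_0^{-1})\gamma^{-1}$, which $\kappa$ kills by the Cartan decomposition.

**Lemma 5.**

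(a) *Suppose $N(A)=N_1\oplus N_2$, with both summands isotropic and stable under $F$ and $\pi$. Let $d$ be the sum of the slopes of $N_1$. Then $\delta_p=(-1)^d\det(\eta\mid N_1)$.*

(b) *Let $H$ be an $f$-space over $\mathbf Q_p$. Suppose a $\pi$-linear similitude $N(A)\cong H\otimes P$ carries $F$ to $b\sigma$, with $b\in G(P)$. Then $\delta_p=c(H)\,\delta[b]$.*

(c) *If $q=p$, then $\delta_p=c(M(A)[1/p])\,(-1)^{\operatorname{ord}_p\Theta(f)}\sqrt\Delta$.*

*Proof.* (a) Choose $e_i\in N_1$ and $e_i'\in N_2$. By elementary divisors, $\kappa(F\sigma_0^{-1})$ is the class of some $(a_i;1)$ with $\sum a_i=d$. Apply (2).

(b) If $H$ is hyperbolic, take $\sigma_0=\sigma$. Otherwise $H$ is the sum of a hyperbolic space, the norm form of $\mathbf Q_{p^2}$, and $p$ times that norm form. Then $H\otimes P$ has a hyperbolic basis such that

* $\sigma$ interchanges $e_1$ and $e_1'$;
* $\sigma$ interchanges $pe_2$ and $e_2'$;
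* $\sigma$ fixes the other basis vectors.

So $\sigma\sigma_0^{-1}$ is an element of $G(W)$ times the value at $p$ of $(0,-1,0,\dots,0;0)$. Its image under $\kappa$ is the element of order two in $\pi_1(G)$. Therefore $\delta_p=-\delta[b]$.

(c) Here $F=\bar\pi\sigma$ on $M(A)\otimes P$, so by (b) we must compute $\delta[\bar\pi]$. Choose the basis so that $\delta(\langle e_i\rangle)=\sqrt\Delta$. On the diagonal torus, let $t_i$ be the eigenvalue on $e_i$ and let $\nu$ be the multiplier.

The weight $\omega=(t_1\cdots t_g)^{1/2}$ pairs integrally with the coroots. Adjoining it to the character lattice defines a central double cover $\tilde G\to G$ over $W$. Consider the connecting homomorphism
$$\partial:G(P)\to H^1(P,\mu_2)=P^\times/P^{\times2}.$$
It sends $G(W)$ to classes of units. It sends the value at $p$ of $(a_i;m)$ to $p^{\sum a_i}$. The Cartan decomposition therefore gives
$$\delta[b]=(-1)^{\operatorname{ord}_p\partial b}\sqrt\Delta .$$

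Let $\rho$ be the representation of $\tilde G$ with minuscule highest weight $\omega$, a half-spin representation. The kernel of the cover acts on it by the sign character. Hence $(\operatorname{tr}\rho(\tilde b))^2\in\partial(b)\cdot P^2$ for any lift $\tilde b\in\tilde G(\bar P)$ of $b$.

The weights of $\rho$ are $\omega\prod_{i\in J}(\sqrt\nu/t_i)$, for subsets $J$ of even size. Thus
$$2\operatorname{tr}\rho=\omega\Big(\prod_i(1+\sqrt\nu/t_i)+\prod_i(1-\sqrt\nu/t_i)\Big).$$
Squaring gives
$$4(\operatorname{tr}\rho)^2=\prod_i\Big(t_i+\frac\nu{t_i}+2\sqrt\nu\Big)+\prod_i\Big(t_i+\frac\nu{t_i}-2\sqrt\nu\Big)+2\prod_i\Big(t_i-\frac\nu{t_i}\Big).$$
Conjugate $\bar\pi$ into the diagonal torus by an element of $G(\bar P)$. By (2), the last product becomes $\sqrt\Delta$. The right side is then $\Theta(f)$, which is non-zero. So $\partial\bar\pi$ is the class of $\Theta(f)$. ∎

**Theorem 6 (reciprocity law).** *For every quasi-polarized $(A,\lambda)$ over $k$ with Weil polynomial $f$,*
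$$\delta_p(A,\lambda)=\sqrt\Delta\ \prod_{\ell\neq p}c(V_\ell A).$$

This is a concrete form of the vanishing of Kottwitz's invariant. As in [K2], we prove it by a CM lift up to isogeny over an extension field. Such a lift always exists.

*Proof.* Let $L\subset\operatorname{End}^0A$ be generated by $\pi$ and a generic symmetric element. It is a maximal étale subalgebra, stable under the Rosati involution. Hence it is a CM algebra of degree $2g$.

For a place $w\mid p$ of $L$, the sum of the slopes of $N(A)_w$ is the integer $d_w=[L_w:\mathbf Q_p]\,w(\bar\pi)/w(q)$. We have $d_w+d_{\bar w}=[L_w:\mathbf Q_p]$. So there is a CM type $\Phi$ with $|\Phi_w|=d_w$ for all $w$. Let $B$ have type $\Phi$.

Over a large field $\mathbf F_{q^m}$, the Frobenius of $\bar B$ lies in $L$ and has the same absolute values as $\pi^m$ at all places. After enlarging $m$, the two are equal. By (T) there is an $L$-linear isogeny $\bar B\to A_{\bar k}$. The pull-back of $\lambda$ differs from the reduced quasi-polarization of $B$ by a totally positive element of $L^+$. After changing the quasi-polarization of $B$, we may assume that they agree.

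Now $H=H_1(B(\mathbf C),\mathbf Q)$ is an $f$-space through $\pi\in L$, and $c(V_\ell A)=c(H\otimes\mathbf Q_\ell)$ for $\ell\ne p$. Take $b$ as in (CM). The torus $\mathbf T_L$ lies in $G$. Since the discriminant is trivial, $\operatorname{Gal}(\bar{\mathbf Q}_p/\mathbf Q_p)$ acts trivially on $\pi_1(G)$. By functoriality, $\kappa(b)\in\pi_1(G)$ is the class of $\mu_\Phi$. So $\delta[b]=\prod_{\varphi\in\Phi}\varphi(\eta)$ by (2). Lemmas 5(b) and 4(c) give
$$\delta_p=c(H\otimes\mathbf Q_p)\prod_{\varphi\in\Phi}\varphi(\eta)=\sqrt\Delta\prod_{\ell\ne p}c(H\otimes\mathbf Q_\ell).\qquad∎$$

## 4. Proof of Theorem 1

Take $A=\prod A_i$, where $A_i$ has Weil polynomial $f_i$. Every quasi-polarization $\lambda$ of $A$ is a product $\prod\lambda_i$. Put $K=\prod K_i$ and $R=\mathbf Z[\pi,\bar\pi]$, and let $K^+=\prod K_i^+$ be the subalgebra fixed by conjugation.

For a finite place $v$ of $K^+$ above $\ell$, let $V_v$ be the $v$-part of $V_\ell A$, or of $M(A)[1/p]$ if $\ell=p$. These parts are mutually orthogonal. If $v$ does not split in $K$, it lies below a symmetric prime $\mathfrak p$. We then call $v$ *free* if $\eta\in\mathfrak p$, and *critical* otherwise. Thus $i$ is rigid exactly when $K_i^+$ has no free place.

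All places of real factors are free, as are all ramified places. A symmetric prime above $p$ contains both $\pi$ and $\bar\pi$, so it gives a free place. Hence critical places are inert and prime to $p$.

Suppose $i$ is rigid. Then $K_i/K_i^+$ is a CM extension unramified at all finite places. So $\chi_{K_i}(-1)=1$, and $[K_i^+:\mathbf Q]$ is even. Also $(\eta_i)=\mathfrak a\bar{\mathfrak a}$ for some ideal $\mathfrak a$. It follows that $\Delta(f_i)$ is a square, as claimed in §1.

At a critical place, $V_v$ is a Hermitian space over an unramified quadratic extension. It has an $\mathcal O_K$-stable lattice $\Lambda_v\subset\Lambda_v^\vee$ such that $\Lambda_v^\vee/\Lambda_v$ is either $0$ or $\mathcal O_K/\mathfrak p$. The parity of the valuation of the determinant decides which case occurs. In the second case we call $v$ *defective* for $\lambda$. Only finitely many places are defective.

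The *colour* of a critical place is the maximal ideal $\mathfrak m=\mathfrak p\cap R$. To give $\mathfrak m$ is to give $\ell$ and the minimal polynomial of $\pi\bmod\mathfrak p$. So two vertices are joined exactly when they have critical places of a common colour. Conjugation is non-trivial on $R/\mathfrak m$, so the degree $[\mathcal O_K/\mathfrak p:R/\mathfrak m]$ is odd.

Steps 1 and 2 follow the ideas of [H2].

**Step 1.** *The quasi-polarization $\lambda$ is principal on some variety quasi-isogenous to $A$ if and only if each colour has an even number of defective places.*

First we construct self-dual lattices $\Lambda_v$ at the non-critical places. They must be $R$-stable, and they must be Dieudonné lattices if $v\mid p$. If $v$ splits as $w\bar w$, take a stable lattice in $V_w$ and add its dual in $V_{\bar w}$.

If $v$ is free, take a maximal stable lattice $\Lambda_v$ on which $\psi$ is integral. Suppose that $\Lambda_v^\vee/\Lambda_v\ne0$. We find a non-zero isotropic submodule, which contradicts maximality.

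* If $v\mid p$, all slopes are $1/2$. So some $x\neq0$ in the quotient is killed by $F$ and $pF^{-1}$. The line $kx$ is isotropic, since $\psi$ is alternating.
* If $v\nmid p$, choose $x\ne0$ killed by $\mathfrak p\cap R$. Conjugation is trivial on $R/(\mathfrak p\cap R)$, so $\psi(x,rx)=-\psi(x,rx)$ for $r\in R$. For odd $\ell$ this shows that $Rx$ is isotropic. For $\ell=2$, write $r=t^2$ in the residue field. Then $\psi(x,rx)=\psi(tx,tx)=0$.

This settles the prime $p$. For $\ell\neq p$ put $\Lambda=\bigoplus_{v\mid\ell}\Lambda_v$. Then $\Lambda^\vee/\Lambda$ is the sum of the $\mathcal O_K/\mathfrak p$ over the defective places. Its part of colour $\mathfrak m$ is a non-degenerate skew-Hermitian space over the finite field $R/\mathfrak m$. The dimension of that space has the same parity as the number of defective places of colour $\mathfrak m$.

If all these dimensions are even, the spaces are hyperbolic. The preimage of a sum of Lagrangian subspaces is then a self-dual $R$-lattice. For almost all $\ell$ we keep $T_\ell A$, and (T) gives the required variety.

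Conversely, the multiplicity of $R/\mathfrak m$ in $\Lambda^\vee/\Lambda$ has the same parity for all integral $R$-lattices $\Lambda$. Indeed, for $\Lambda'\subset\Lambda$ the modules $\Lambda/\Lambda'$ and $\Lambda'^\vee/\Lambda^\vee$ are dual, and $\bar{\mathfrak m}=\mathfrak m$. So the existence of a self-dual lattice forces all the parities to be even.

**Step 2.** *By changing $\lambda_i$, we can change the set of defective places of $K_i^+$ by any finite set of critical places of even size. If $i$ is not rigid, we can change it by any finite set of critical places.*

We may assume $K_i$ is CM. Let $Y$ be a set of non-split finite places of even size. By (C) there is a totally positive $t\in K_i^+$ with $\chi_v(t)=-1$ exactly for $v\in Y$. By [H2, Theorem 4.1], every totally positive element of $K_i^+$ is the reduced norm of a totally positive symmetric $s\in\operatorname{End}^0A_i$. Replacing $\lambda_i$ by $\lambda_is$ changes defectiveness exactly at the critical places in $Y$. If $i$ is not rigid, we may include a free place in $Y$ to correct its parity.

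**Step 3.** *If $i$ is rigid and $K_i^+$ has $r_i$ defective places, then $(-1)^{r_i}=\varepsilon_i$.*

Let $\ell\neq p$. If no place of $K_i^+$ above $\ell$ is defective, then $c(V_\ell A_i)=1$ by Lemma 4(a). By Lemma 4(b), each defective place changes this sign. Theorem 6 therefore gives
$$\delta_p(A_i,\lambda_i)=(-1)^{r_i}\sqrt{\Delta(f_i)}.$$

Now apply Lemma 5(a) to $N_1=\ker f_i^\circ(\pi)$ and its complementary sum of eigenspaces. Since $F^a=\bar\pi$ on $M(A_i)$, the slopes of $N_1$ have sum $\dim A_i-\operatorname{ord}_p(f_i^\circ(0))/a$. As $\dim A_i$ is even, we get $\delta_p(A_i,\lambda_i)=\varepsilon_i\sqrt{\Delta(f_i)}$. This proves the claim.

**Step 4: the criterion.** Suppose the class contains a principally polarized variety, and take the corresponding $\lambda$. A colour that occurs in a component $S$ occurs in no other component. So $S$ has an even number of defective places, by Step 1. If all vertices of $S$ are rigid, Step 3 gives $\prod_S\varepsilon_i=1$.

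Conversely, assume the sign conditions. Each edge supplies two critical places of the same colour, one at each end. Symmetric differences of such pairs give sets $Z$ with an even number of places of each colour. The parities of $Z$ at the vertices can be prescribed arbitrarily, provided their sum on each component is even.

By hypothesis, we can therefore arrange that at each rigid vertex $i$ the parity of $Z$ is odd exactly when $\varepsilon_i=-1$. By Steps 2 and 3, some $\lambda$ has $Z$ as its set of defective places. Step 1 now applies.

**Step 5: the formula for odd $a$.** Put $x=f_i^\circ(\sqrt q)$, $y=f_i^\circ(-\sqrt q)$, $z=f_i^\circ(0)$ and $d=\operatorname{ord}_p(z)/a$. Since $f_i^\circ$ has even degree,
$$f_i^+(2\sqrt q)=\frac{x^2}z,\qquad f_i^+(-2\sqrt q)=\frac{y^2}z,\qquad\prod_{f_i^\circ(\alpha)=0}\Big(\alpha-\frac q\alpha\Big)=\frac{xy}z.$$
Hence $\Theta(f_i)=(x+\varepsilon_i(-1)^dy)^2/z$. Now $x+y\in\mathbf Q_p$ and $x-y\in\sqrt q\,\mathbf Q_p$. So the valuation of the numerator is even exactly when $\varepsilon_i(-1)^d=1$. Since $\operatorname{ord}_pz\equiv d\pmod2$, we obtain $(-1)^{\operatorname{ord}_p\Theta(f_i)}=\varepsilon_i$. ∎

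## 5. Proof of Theorem 2

Let $q=p$. Put $\hat T(A)=M(A)\times\prod_{\ell\ne p}T_\ell A$ and $\hat V(A)=\hat T(A)\otimes\mathbf Q$.

For each Galois orbit in $\Pi$, choose a simple variety $A_i$ with a quasi-polarization $\lambda_i$. Over $\mathbf F_p$, the algebra $\operatorname{End}^0A_i$ is the CM field $K_i=\mathbf Q(\pi_i)$ [Wa, Theorem 6.1]. So $\hat V(A_i)$ is free of rank one over $K_i\otimes\mathbf A_f$. Choose a generator $x_i$.

**The functor.** Put $X(A)=\bigoplus_i\operatorname{Hom}^0(A_i,A)$. Evaluation at the $x_i$ identifies $X(A)\otimes\mathbf A_f$ with $\hat V(A)$. Define
$$\Lambda(A)=X(A)\cap\hat T(A).$$
The functor $X$ is an equivalence on the categories up to isogeny. Over $\mathbf F_p$, a Dieudonné lattice is just a $\mathbf Z_p$-lattice stable under $\pi$ and $\bar\pi$. So (T) shows that $\Lambda$ is an equivalence satisfying property 1. It remains to choose $\lambda_i$ and $x_i$ correctly.

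**The meaning of admissibility.** Let $\Pi=\Phi\sqcup\bar\Phi$ be any decomposition. It gives a CM type of each $K_i$. Choose $\xi_i\in K_i$ positive for that type. The pairing of $\lambda_i$ is
$$(yx_i,\ zx_i)\longmapsto\operatorname{Tr}(\tau_i\xi_iy\bar z)$$
for a finite idele $\tau_i$ of $K_i^+$.

Let $S$ be a finite set of indices, and let $f_S$ be the Weil polynomial of $A_S=\prod_{i\in S}A_i$. Suppose $\Delta(f_S)$ is a square. We compute in two ways the product of the Clifford invariants of $A_S$ over all primes, including $p$. By Theorem 6 and Lemma 5(c), it is $(-1)^{\operatorname{ord}_p\Theta(f_S)}$. By Lemma 4(b) and (c), it is
$$\prod_{i\in S}\chi_{K_i}(\tau_i)\cdot\frac1{\sqrt{\Delta(f_S)}}\prod_{\alpha\in\Phi,\ f_S(\alpha)=0}(\alpha-\bar\alpha).$$
So $\Phi$ is admissible if and only if
$$\prod_{i\in S}\chi_{K_i}(\tau_i)=1\quad\text{whenever }\Delta(f_S)\text{ is a square.}\tag{3}$$

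Replacing one element of the CM type of $K_i$ by its conjugate multiplies $\xi_i$ by an element of $K_i^+$ of negative norm. This changes the sign of $\chi_{K_i}(\tau_i)$. We can therefore make all these signs $+1$, so admissible $\Phi$ exist.

**Normalization.** Let $\Phi$ be admissible. By (C), the character $\prod_{i\in S}\chi_{K_i}$ is trivial on $\hat{\mathbf Z}^\times$ exactly when $\Delta(f_S)$ is a square. By (3) and duality for finite groups, any finitely many of the equations $\chi_{K_i}(u)=\chi_{K_i}(\tau_i)$ have a common solution $u\in\hat{\mathbf Z}^\times$. By compactness, they all do.

By (C), we can write $\tau_i=ut_iz_i\bar z_i$ with $t_i\in K_i^+$ totally positive. Replace $\lambda_i$ by $\lambda_it_i^{-1}$ and $x_i$ by $z_i^{-1}x_i$. Then $\tau_i=u$ for all $i$.

**Duality and positivity.** Multiply every Weil pairing $\hat T(A)\times\hat T(A^\vee)\to\hat{\mathbf Z}$ by $u^{-1}$. The new pairing is rational on $X(A)\times X(A^\vee)$. This holds for $A_i$ by construction, and for all $A$ by additivity and compatibility with quasi-isogenies. Hence it restricts to a perfect pairing $\Lambda(A)\times\Lambda(A^\vee)\to\mathbf Z$. This proves property 2.

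Finally, identify $A$ up to isogeny with $\prod A_i^{n_i}$, and let $\lambda_0$ be the product quasi-polarization. A homomorphism $A\to A^\vee$ has the form $\lambda_0s$, with $s\in\prod\operatorname{Mat}_{n_i}(K_i)$. On the $i$-th factor its bilinear form is $\operatorname{Tr}(\xi_i\,y^{\mathsf t}\,\overline{s_iz})$.

This form is alternating exactly when $s$ is Hermitian. Since the $\xi_i$ are $\Phi$-positive, $\psi(y,J_\Phi y)$ is then positive definite exactly when $s$ is totally positive. That is the condition for $\lambda_0s$ to be a polarization. ∎

## 6. Proof of Theorem 3

### 6.1. Models

Let $K$ be a CM field or a totally real field. A *$K$-model* $\mathcal V$ of weight $m$ and degree $n$ consists of:

* a central simple $K$-algebra $D$ of degree $n$, with a positive involution $*$;
* a $D\otimes\mathbf A_f^p$-module $V$, free of rank $n$ over $K\otimes\mathbf A_f^p$;
* an isocrystal $(N,F)$ over $P$ with an action of $D$, free of rank $n$ over $K\otimes P$;
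* perfect $(-1)^m$-symmetric forms $\psi$ on $V$ and $N$, with $\psi(dx,y)=\psi(x,d^*y)$ and $\psi(Fx,Fy)=p^m\sigma\psi(x,y)$.

Then $D\otimes\mathbf Q_p=\operatorname{End}_K(N,F)$, so $N_w$ has a single slope for each place $w\mid p$ of $K$. The forms $\psi$ are traces of sesquilinear forms over $K$. So models can be tensored over $K$, and weights and slopes add.

For a finite idele $\tau$ of $K^+$, the *twist* $\mathcal V(\tau)$ has the forms $\psi(x,\tau y)$.

Let $X\neq0$ be a finitely generated right $D$-module with a positive definite Hermitian form $h$. Then $(\operatorname{End}_DX,\ X\otimes_DV,\ X\otimes_DN,\ \psi_h)$ is a model. We call it, and any model isomorphic to it, *equivalent* to $\mathcal V$, and write $\sim$. By Hermitian Morita theory, this is an equivalence relation compatible with twists and tensor products. Equivalent models give equivalent categories of triples $(X,T,M)$, with the same sets of forms $\psi_h$.

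For a CM field $K$, (C) gives
$$\chi_K(\tau)=1\ \Longrightarrow\ \mathcal V(\tau)\sim\mathcal V.\tag{4}$$
In degree one the converse also holds, since an equivalence is then given by a totally positive scalar and a finite idele of $K$.

**Lemma 7.** *If two $K$-models $\mathcal V,\mathcal V'$ have the same weight and slopes, then $\mathcal V'\sim\mathcal V(\tau)$ for some $\tau$.*

*Proof.* The weight and the slopes determine all local invariants of $D$. After an equivalence we may therefore assume $D=D'$. Two positive involutions differ by conjugation by a positive symmetric element. So we may also assume that the involutions agree.

The modules $V$ and $V'$ are then isomorphic. The isocrystal $\operatorname{Hom}_D(N,N')$ has rank one over $K\otimes P$ and slope zero, so it has an $F$-invariant generator. Thus $N\cong N'$. The two systems of forms now differ by a central symmetric element, which is $\sigma$-invariant at $p$. This element is $\tau$. ∎

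Let $B/\bar k$ be an abelian variety with an action of $K$ up to isogeny and a quasi-polarization inducing conjugation on $K$. Call $B$ *basic* if each $N(B)_w$ has a single slope.

**Lemma 8.** *If $B$ is basic, then $\mathcal V(B)=(\operatorname{End}^0_KB,\ V^pB,\ N(B),\ \psi)$ is a model of weight one. Two basic varieties with the same slopes have equivalent models.*

*Proof.* Consider the roots in $\bar K$ of the minimal polynomial over $K$ of a Frobenius of $B$. They have equal absolute values at every place, so their ratios are roots of unity. Hence a power of Frobenius lies in $K$. By (T), $\mathcal V(B)$ is a model.

For two such varieties $B,B'$ with the same slopes, suitable powers of Frobenius are the same element of $K$. Put $D=\operatorname{End}^0_KB$ and $X=\operatorname{Hom}^0_K(B,B')$. By (T), $B'$ is isogenous to $X\otimes_DB$. The positive form $h(x,y)=\lambda^{-1}x^\vee\lambda'y$ gives the equivalence. ∎

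Let $A_\pi/k$ be simple with Weil number $\pi$. It is basic for $K=\mathbf Q(\pi)$, with slope $w(\bar\pi)/w(q)$ at $w$. By (T), Theorem 3 holds for the models $\mathcal V(A_\pi)$, with $X=\bigoplus\operatorname{Hom}^0(A_\pi,A)$. The condition $F^aM=\bar\pi M$ says precisely that $M$ descends to $W(k)$.

Since $\mathbf A_f^\times=\mathbf Q_{>0}\hat{\mathbf Z}^\times$, the theorem remains true if all these models are twisted by the same element of $\mathbf A_f^\times$. So it suffices to construct models $\mathcal V_\pi$ such that
$$\mathcal V_\pi\sim\mathcal V(A_\pi)(u)\quad\text{for all }\pi\in\Pi,\text{ with one }u\in\mathbf A_f^\times.\tag{5}$$

### 6.2. The recipe

**CM models.** Fix a finite extension $P'/P$ that splits the finitely many CM fields occurring in this subsection. Fix a uniformizer $\varpi$ of $P'$ with norm $p$. One exists because the norm $P'^\times\to P^\times$ is surjective.

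For a CM type $\Phi$ of $K$, choose a $\Phi$-positive $\xi$. Let $\mathcal V_\Phi$ be the model of weight one given by
$$D=K,\quad V=K\otimes\mathbf A_f^p,\quad N=K\otimes P,\quad F=N_{P'/P}(\mu_\Phi(\varpi))\,\sigma,\quad\psi=\operatorname{Tr}(\xi x\bar y).$$

**Non-real $\pi$.** Put $K=\mathbf Q(\pi)$, and for $w\mid p$ put $d_w=[K_w:\mathbf Q_p]\,w(\bar\pi)/w(q)$. If $d_w\notin\mathbf Z$, then $w\ne\bar w$. Let $\Sigma$ contain one place from each such pair $\{w,\bar w\}$.

Choose a CM type $\Phi$ with $|\Phi_w|=d_w$ when $d_w\in\mathbf Z$, and with $|\Phi_w|=\lfloor d_w\rfloor$ when $w\in\Sigma$. For $w\in\Sigma$ write
$$d_w-\lfloor d_w\rfloor=k_w/n_w,\qquad 0<k_w<n_w,\qquad k_w\text{ even}.$$

Let $\mathcal U_w$ be *any* model of weight zero with slope $1/(n_w[K_w:\mathbf Q_p])$ at $w$, the opposite slope at $\bar w$, and slope zero elsewhere. To write one down, take the division algebra with the corresponding invariants $\pm1/n_w$ at $w$ and $\bar w$. Then take any positive involution, any local modules with these slopes, and any compatible forms. Existence also follows from §6.3. Define
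$$\mathcal V_\pi=\mathcal V_\Phi\otimes\bigotimes_{w\in\Sigma}\mathcal U_w^{\otimes k_w}.$$

By Lemma 7, the choice of $\mathcal U_w$ is ambiguous only by a twist. By (4), that twist disappears in an even tensor power. If $\operatorname{End}^0A_\pi$ is commutative, then $\Sigma$ is empty and $\mathcal V_\pi=\mathcal V_\Phi$.

**Real $\pi$.** Take a $\mathbf Q$-model $\mathcal S$ of weight one, degree two and slope $1/2$. Its algebra is the quaternion algebra ramified at $p$ and $\infty$.

Choose finitely many imaginary quadratic subfields $E_j$ of this algebra whose discriminants generate, modulo squares, a group containing $\Delta$ of the minimal polynomial of each non-real element of $\Pi$. This is possible because the negative rationals that are non-squares in $\mathbf Q_p$ generate $\mathbf Q^\times/\mathbf Q^{\times2}$. Choose a CM type $\Phi_j$ of each $E_j$.

Restricting the action gives $E_j$-models $\mathcal S|E_j$ of degree one. Twist $\mathcal S$ so that
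$$\mathcal S|E_j\sim\mathcal V_{\Phi_j}\quad\text{for all }j.\tag{6}$$
These are finitely many sign conditions, and we show below that they can be met. For real $\pi$, put $\mathcal V_\pi=\mathcal S\otimes_{\mathbf Q}\mathbf Q(\pi)$.

### 6.3. Proof of (5)

Apply (CM) and (K) to the product of all the CM fields in the recipe, with their chosen types. We may $\sigma$-conjugate $b$ to the element used to define the models $\mathcal V_\Phi$. The similitude factor at $p$ is then $\sigma$-invariant. So there are CM varieties $B_\Phi$ and a single $u\in\mathbf A_f^\times$ such that
$$\mathcal V_\Phi\cong\mathcal V(\bar B_\Phi)(u)\quad\text{for all the types }\Phi\text{ used.}\tag{7}$$

We need the following form of Tate's theorem, due to Kisin, Madapusi Pera and Shin [KMS, §2.1 and Theorem 6].

> Let $(\mathbf G,\mathbf X)$ be a Shimura datum of Hodge type. Let $C/\bar{\mathbf Q}$ be the abelian variety at a point of the Shimura variety, and suppose it has good reduction $\bar C$. Let $I$ be the $\mathbf Q$-group of self-quasi-isogenies of $\bar C$ that fix the tensors defining $\mathbf G$ in all $\ell$-adic realizations and in the crystalline realization. Then, for $\ell\ne p$, the group $I_{\mathbf Q_\ell}$ is the centralizer in $\mathbf G_{\mathbf Q_\ell}$ of a sufficiently divisible power of Frobenius.

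We use the conclusion for only one $\ell$.

**Non-real $\pi$.** Put $B_0=B_\Phi$. If $\Sigma$ is empty, then (5) follows from (7) and Lemma 8. In general we realize the tensor product in the recipe by an abelian variety. For this we use Satake's exterior power embeddings [Sa] for unitary groups of signature $(n-1,1)$.

*Auxiliary varieties.* For $w\in\Sigma$, choose an embedding $\varphi_w\notin\Phi$ that induces $w$. Choose a totally real extension $E/K^+$ of degree $n_w$ with only one place above $w|_{K^+}$. Start with the CM type of $KE$ induced from $\Phi$, and replace one extension of $\bar\varphi_w$ by its conjugate. Let $B_w$ be a polarized CM variety of the resulting type.

By (CM), $\bar B_w$ is basic for $K$. Its slopes exceed those of $\bar B_0$ by exactly the slopes of $\mathcal U_w$. Hence
$$\mathcal U_w'=\operatorname{Hom}_K\big(\mathcal V(\bar B_0),\mathcal V(\bar B_w)\big)$$
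is a model of weight zero with the same slopes as $\mathcal U_w$. Its algebra is $D_w=\operatorname{End}^0_K\bar B_w$. Since $k_w$ is even, Lemma 7 and (4) give
$$\mathcal U_w'^{\otimes k_w}\sim\mathcal U_w^{\otimes k_w}.\tag{8}$$

Let $H_0$ and $H_w$ be the first rational homology groups of $B_0$ and $B_w$. Then $U_w=\operatorname{Hom}_K(H_0,H_w)$ is a polarized Hodge structure of weight zero. On $U_w$, the cocharacter defined by the CM types has weights $(1,0,\dots,0)$ at $\varphi_w$, weights $(-1,0,\dots,0)$ at $\bar\varphi_w$, and weight zero elsewhere. Therefore it has only the weights $0$ and $1$ on the polarized Hodge structure
$$H=H_0\otimes_K\bigotimes_{w\in\Sigma}{\textstyle\bigwedge_K^{k_w}}U_w .\tag{9}$$
So $H$ is the homology of a polarized abelian variety $B$. This variety has CM, so it is defined over $\bar{\mathbf Q}$ and has good reduction.

The identification (9) is a Hodge class between CM varieties. Its étale realizations are Galois-invariant over some number field. By specialization and crystalline comparison, it identifies $V^p\bar B$ and $N(\bar B)$ with the corresponding modules of
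$$\mathcal V'=\mathcal V(\bar B_0)\otimes\bigotimes_{w\in\Sigma}{\textstyle\bigwedge^{k_w}}\mathcal U_w',$$
compatibly with $F$ and the forms.

Here $\bigwedge^{k_w}\mathcal U'_w$ is cut out of $\mathcal U_w'^{\otimes k_w}$ by the antisymmetrizer. This is a non-zero self-adjoint idempotent in $D_w^{\otimes k_w}$ [KMRT, §10.A]. In particular, $\bigwedge^{k_w}\mathcal U'_w\sim\mathcal U_w'^{\otimes k_w}$. It also follows that $\bar B$ is basic and has the same slopes as $A_\pi$.

*Comparison of the algebras.* We claim that this identification carries the algebra $D'$ of $\mathcal V'$ onto $\operatorname{End}^0_K\bar B$.

Let $\mathbf G=\mathbf T_K\times\prod_w\mathrm U(U_w)$, regarded as a $\mathbf Q$-group. It acts faithfully by symplectic similitudes on $H_0\oplus\bigoplus H_w\oplus H$, through $H_w=H_0\otimes_KU_w$ and (9). The Hodge structure factors through $\mathbf G_{\mathbf R}$ and is non-central in each unitary factor. So it defines a Shimura datum of Hodge type. Apply the quoted theorem to $C=B_0\times\prod B_w\times B$.

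A power of Frobenius acts on $\bar B_0$ and on each $\bar B_w$ by an element of $K$. It is therefore central in $\mathbf G$, and $I_{\mathbf Q_\ell}=\mathbf G_{\mathbf Q_\ell}$. Consider the homomorphism
$$I\to\mathbf T_K\times\prod_w\mathrm U(D_w),\qquad(t,(g_w),g)\mapsto(t,(t^{-1}g_w)).$$
By (T) it is an isomorphism over $\mathbf Q_\ell$, and hence over $\mathbf Q$.

Consequently, for any unitary elements $\gamma_w\in D_w$, there is an element of $\operatorname{End}^0_K\bar B$ that acts as $1\otimes\bigotimes\bigwedge^{k_w}\gamma_w$ in every realization. These operators span $D'$ over $K$. Indeed, the rational points of a unitary group are Zariski dense, and $\bigwedge^{k_w}$ is an irreducible representation of $\mathrm{GL}_{n_w}$. Thus $D'\subset\operatorname{End}^0_K\bar B$. The dimensions agree, which proves the claim.

We have shown that $\mathcal V'\cong\mathcal V(\bar B)$. Lemma 8 and (8) now give
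$$\mathcal V(A_\pi)\sim\mathcal V(\bar B)\sim\mathcal V(\bar B_0)\otimes\bigotimes_w\mathcal U_w^{\otimes k_w}.$$
Twisting by $u$ and using (7) proves (5) for non-real $\pi$.

**Real $\pi$.** Let $\mathcal E/\bar k$ be a supersingular elliptic curve. By Lemma 7, and because both models have the same quaternion algebra, $\mathcal S\cong\mathcal V(\mathcal E)(u')$ for some $u'\in\mathbf A_f^\times$. By Lemma 8 and (7),
$$\mathcal S|E_j\sim\mathcal V_{\Phi_j}(u'/u).$$
So (6) says that $\chi_{E_j}(u'/u)=1$ for all $j$. This can be achieved by twisting $\mathcal S$.

By the choice of the $E_j$ and (C), condition (6) implies $\chi_{\mathbf Q(\pi)}(u'/u)=1$ for every non-real $\pi\in\Pi$. By (4), relation (5) therefore holds for these $\pi$ with $u'$ in place of $u$.

For real $\pi$, Lemma 8 gives $\mathcal V(A_\pi)\sim\mathcal V(\mathcal E)\otimes\mathbf Q(\pi)$. So (5) holds with $u'$ for the real Weil numbers as well. This proves Theorem 3. ∎

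## 7. Examples

**Known cases.** For an ordinary class, take $f^\circ$ to be the unit-root factor. The product of the $\alpha-q/\alpha$ is then congruent modulo $q$ to the middle coefficient of $f$. For $q>2$, Theorem 1 thus gives Howe's congruence criterion [H1].

For $x^4-qx^2+q^2$, with $q$ a non-square and $p\equiv1\pmod3$, the vertex is rigid and $\Theta=4q$. So there is no principal polarization, in agreement with [HMNR].

**A family of fourfolds.** Let $p\ne3,5$ satisfy $p\not\equiv\pm1\pmod{15}$. Put $q=p^2$ and $\zeta=e^{2\pi i/15}$. Then $p\zeta$ is the Weil number of a simple supersingular fourfold. It is rigid, because $\zeta-\zeta^{-1}$ is a unit and no prime above $p$ is symmetric.

We can take the roots of $f^\circ$ to be the $p\zeta^j$ with $j\in J$, where $J$ is one of $\{1,2,4,8\}$, $\{1,4,7,13\}$, $\{1,2,7,11\}$ that is stable under multiplication by $p$. Then $\operatorname{ord}_p(f^\circ(0))/a=2$, and
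$$\prod(\alpha-q/\alpha)=16p^4\prod_{j\in J}\sin(2\pi j/15)<0.$$
So none of these isogeny classes contains a principally polarized variety.

**The undecided example of [BKM1].** Let $f=x^8+16$ over $\mathbf F_2$, and $R=\mathbf Z[\pi,\bar\pi]$. Table 1 of [BKM1] leaves open whether the number of principally polarized varieties with endomorphism ring $R$ is $8$ or $0$. We show that it is $0$.

Here $f^+=x^4-8x^2+8$, $\Delta=64$ and $\Theta=32$. By (1), $\Phi$ is admissible exactly when $\prod_{\varphi\in\Phi}\varphi(\eta)=-8$.

Put $\beta=\pi+\bar\pi$. The trace dual of $R$ is generated by $(\eta f^{+\prime}(\beta))^{-1}$, so $R$ is Gorenstein. By Theorem 2, a principally polarized variety with ring $R$ gives an invertible ideal $\mathfrak a$ and an element $t\in K^+$ such that $t\mathfrak a\bar{\mathfrak a}=R$ and $t/(\eta f^{+\prime}(\beta))$ is $\Phi$-positive. Since $f^{+\prime}(\beta)$ has positive norm, this forces $N_{K^+/\mathbf Q}(t)<0$.

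On the other hand, at each prime $\ell$ the element $t$ is a norm times a unit of $\mathbf Z_\ell[\beta]$. We have $K=K^+(\sqrt{-1})$, which is unramified at the odd primes. Units of $\mathbf Z_2[\beta]$ have norm $1$ modulo $4$, because $f^+\equiv x^4\pmod4$. Hence $\chi_K(t)=1$, so $N_{K^+/\mathbf Q}(t)>0$. This is a contradiction.
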